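\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\pt}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ul}[1]{[\![\,#1\,]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The global attractor at low Mach number]{Regularity and finite dimension of the global attractor of the compressible Navier--Stokes equations at low Mach number}
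\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time dynamics of finite energy weak solutions to the isentropic compressible Navier--Stokes equations in a bounded domain with non-slip boundary condition and an arbitrarily large steady force. In two dimensions, for every $\gamma>1$ and all sufficiently small Mach numbers, we prove that the global attractor consists of strong solutions without vacuum. Its fractal dimension is at most a constant times the Grashof number, where the constant depends only on the domain. Moreover, the attractor is upper semicontinuous in the incompressible limit, and finitely many solenoidal velocity modes determine the asymptotic behavior of every weak solution. In three dimensions, for $\gamma>5/3$, we prove that every steady weak solution is strong when the Mach number is small.
\end{abstract}

\maketitle

\section{Introduction}

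Consider a viscous gas which fills a smooth bounded domain $\Omega\subset\R^d$, $d=2,3$, sticks to the wall, and is kept in motion by a body force $f$. In non-dimensional variables, its density $\rho$ and velocity $u$ obey
\begin{equation}\label{CNS}
\begin{cases}
\pt_t\rho+\dv(\rho u)=0,\\
\pt_t(\rho u)+\dv(\rho u\otimes u)+\ep^{-2}\nabla p(\rho)=Lu+\rho f,\\
u|_{\pt\Omega}=0,\qquad \av{\rho}=1.
\end{cases}
\end{equation}
Here $\ep\in(0,1]$ is the Mach number and $\av{\cdot}$ is the mean value over $\Omega$. The viscous operator is $L=\mu\Delta+\lambda\nabla\dv$, with constants $\mu>0$ and $\lambda\ge0$. The pressure and the force satisfy
\begin{equation}\label{gamma}
p(\rho)=\frac{\rho^\gamma}{\gamma},\qquad \gamma>1\ \ (d=2),\qquad \gamma>\frac53\ \ (d=3),\qquad f=f(x)\in H^1\cap L^\infty(\Omega).
\end{equation}
We call $(\Omega,\mu,\lambda,\gamma,f)$ the \emph{data}. The force need not be a gradient, and the Grashof number
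\[
\Gr=\mu^{-2}\|f\|_{L^2}
\]
may be arbitrarily large. The formal limit of \eqref{CNS} as $\ep\to0$ is
\begin{equation}\label{INS}
\pt_tv+v\cdot\nabla v+\nabla\Pi=\mu\Delta v+f,\qquad \dv v=0,\qquad v|_{\pt\Omega}=0.
\end{equation}

The long time dynamics of \eqref{INS} in two dimensions is finite dimensional. Foias and Prodi \cite{FP1967} found that finitely many modes determine the asymptotic behavior of a solution. The global attractor $\cA_0$ consists of regular solutions, and the method of Constantin and Foias \cite{CF1985}, combined with the Lieb--Thirring inequality, bounds its fractal dimension by $c(\Omega)\Gr$; see \cite[Chapter VI]{Temam}.

For \eqref{CNS}, global solutions with general initial states are the weak solutions of Lions \cite{Lions} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP,FBook}. Feireisl and Petzeltov\'a \cite{FPabs,FPcomp} proved that they have a bounded absorbing set and are asymptotically compact, and Feireisl \cite{F2003} constructed the global attractor. This attractor is made of weak solutions defined for all $t\in\R$. The construction does not tell whether their densities are bounded, whether they contain vacuum, whether they are determined by their initial values, or whether the attractor has finite dimension. For heat conducting fluids, an attractor was obtained by Feireisl and \'Swierczewska-Gwiazda \cite{FS}. Feireisl, Lu and Sun \cite{FLS} showed that it is a single steady state when the driving is weak; see \cite{FLSY} for a recent account.

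Under large forces, finite dimensionality was established by Hoff and Ziane \cite{HZ2000,HZ2003} in one space dimension, and by Ghidaglia and Temam \cite{GT} for a planar model with artificial compressibility. As far as we know, it has remained open for the system \eqref{CNS} with $d\ge2$. Related questions of data assimilation have recently been studied in \cite{F2026,FN2025}.

The steady problem shows a similar gap. Weak solutions exist for large forces \cite{Lions}, but in the presence of vacuum they need not be smooth. For small Mach number, Choe and Jin \cite{CJ2000} and, with heat conduction, Dou et al.\ \cite{DJJY} constructed strong solutions for large forces. These existence theorems do not exclude further, irregular, weak solutions.

The limit $\ep\to0$ on finite time intervals was justified for weak solutions by Lions and Masmoudi \cite{LM} and by Desjardins et al.\ \cite{DGLM}. For local strong solutions with non-slip boundary condition and well-prepared data, see Bessaih \cite{B1995} and the recent work of Gu et al.\ \cite{GJJO}. Our starting point is the paper of Chen and Ju \cite{CJ2023}, who obtained estimates uniform in both time and Mach number for small perturbations of the plane Couette flow at small Reynolds number. They close a relative entropy estimate without higher derivatives, draw the dissipation of the density from the Stokes system as in \cite{MN}, and then control higher derivatives with weights in $\ep$.

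Our aim is to carry this scheme over to large forces and weak solutions, and thereby to answer the above questions at low Mach number. We use the following notation.

\noindent$\bullet$ $\|\cdot\|_a$ is the norm of $L^a(\Omega)$, $\|\cdot\|=\|\cdot\|_2$, and $\int$ without limits is the integral over $\Omega$. We put $D(u,\Phi)=\int(\mu\nabla u:\nabla\Phi+\lambda\dv u\dv\Phi)$.

\noindent$\bullet$ For a function $a$ on a time interval $I$, $\ul{a}=\sup_t\|a\|_{L^2(I\cap(t,t+1))}$.

\noindent$\bullet$ $P$ is the Leray projector and $Q=\mathrm{Id}-P$. With $e_j$ the orthonormal eigenfunctions of the Stokes operator, $P_Nw=\sum_{j\le N}(\int w\cdot e_j)e_j$.

\noindent$\bullet$ The relative energy and the energy are
\[
\cE(\rho,u|r,U)=\int\Big(\frac12\rho|u-U|^2+\ep^{-2}H(\rho|r)\Big),\qquad E=\cE(\rho,u|1,0),
\]
where $(\gamma-1)H(\rho|r)=p(\rho)-p(r)-p'(r)(\rho-r)$.

A \emph{weak solution} on an open interval $I$ is a pair with $0\le\rho\in C_w(I;L^\gamma)$, $\av\rho=1$, $\rho u\in C_w(I;L^{2\gamma/(\gamma+1)})$, $u\in L^2_{loc}(I;H^1_0)$ and $E\in L^\infty_{loc}(I)$, which has the following properties. The momentum equation holds in $\mathcal D'(I\times\Omega)$. After extension by zero, the continuity equation and its renormalized form
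\begin{equation}\label{renorm}
\pt_t\chi(\rho)+\dv(\chi(\rho)u)+\big(\rho\chi'(\rho)-\chi(\rho)\big)\dv u=0
\end{equation}
hold in $\mathcal D'(I\times\R^d)$, for all $\chi\in C^1[0,\infty)$ that are constant near infinity. Finally,
\begin{equation}\label{energy}
E'+D(u,u)\le\int\rho f\cdot u\qquad\text{in }\mathcal D'(I).
\end{equation}
Such solutions exist on $(0,\infty)$ for all initial states of finite energy \cite{FNP,FBook}. Values of $E$ and $\cE$ at a given time are computed from the weakly continuous functions $\rho$ and $\rho u$.

A solution $(r,U)$ is \emph{strong} if, locally in time, $r$ has a positive lower bound and
\[
r\in L^\infty H^2,\qquad r_t\in L^\infty H^1,\qquad U\in L^\infty H^2\cap L^2H^3,\qquad U_t\in L^\infty L^2\cap L^2H^1.
\]
Its size on an interval $I$ is measured by
\begin{equation}\label{N}
\begin{aligned}
\cN_I(r,U)={}&\operatorname*{ess\,sup}_I\big(\|U\|_{H^2}+\|U_t\|+\ep^{-1}\|r_t\|+\ep^{-2}\|r-1\|_{H^1}+\ep^{-1}\|r-1\|_{H^2}\big)\\
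&+\ul{\|U\|_{H^3}+\|U_t\|_{H^1}}.
\end{aligned}
\end{equation}
A weak solution is \emph{entire} if $I=\R$ and $E$ is bounded. The global attractor is the set
\[
\cA_\ep=\{(\rho,u)(0):\ (\rho,u)\text{ is an entire weak solution of \eqref{CNS}}\}.
\]
Our main result is the following.

\begin{theorem}\label{main1}
Let $d=2$, assume \eqref{gamma}, and let $f\not\equiv0$. There are positive constants $\ep_0$ and $\Lambda$, depending only on the data, such that the following statements hold for $\ep<\ep_0$.

\noindent{\rm(a)} Every entire weak solution is strong, and $\cN_\R(\rho,u)\le\Lambda$. The set $\cA_\ep$ is nonempty and compact in $H^1\times H^1$. On this set \eqref{CNS} generates a semigroup $\Sigma(t)$ of maps which are Lipschitz in $L^2\times L^2$, and $\Sigma(t)\cA_\ep=\cA_\ep$.

\noindent{\rm(b)} For each $E_0>0$,
\[
\inf_{(r,U)\in\cA_\ep}\cE\big(\rho(t),u(t)|r,U\big)\to0\qquad\text{as }t\to\infty,
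\]
uniformly over all weak solutions on $(0,\infty)$ with $\limsup_{t\downarrow0}E(t)\le E_0$.

\noindent{\rm(c)} The fractal dimension of $\cA_\ep$ in $L^2\times L^2$ satisfies
\[
\dim_F\cA_\ep\le c(\Omega)\,\Gr,
\]
where $c(\Omega)$ depends only on $\Omega$.

\noindent{\rm(d)} $\sup_{(\rho,u)\in\cA_\ep}\inf_{v\in\cA_0}\|u-v\|_{H^1}\to0$ as $\ep\to0$.
\end{theorem}

\begin{remark}
The threshold $\ep_0$ does not depend on $E_0$. The initial states in {\rm(b)} may have vacuum, unbounded density and supersonic velocity. The continuity equation does not smooth the density, so the regularity in {\rm(a)} is acquired only in infinite time.
\end{remark}

\begin{remark}
The bound in {\rm(c)} has the same form as the incompressible one and involves none of $\ep$, $\gamma$, $\lambda$. The threshold $\ep_0$ does depend on the force, and our proof gives no explicit value for it. We make no claim for Mach numbers of order one.
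\end{remark}

The next result is a compressible Foias--Prodi theorem. It requires no information on the density or on the gradient part of the velocity.

\begin{theorem}\label{main2}
Let $d=2$ and assume \eqref{gamma}. There are $\ep_0>0$ and $N\in\mathbb N$, depending only on the data, with the following property. If $\ep<\ep_0$ and two weak solutions on $(0,\infty)$ satisfy $\int_t^{t+1}\|P_N(u_1-u_2)\|^2ds\to0$ as $t\to\infty$, then
\[
\|(\rho_1-\rho_2)(t)\|_\gamma+\|(\rho_1u_1-\rho_2u_2)(t)\|_1+\int_t^{t+1}\|u_1-u_2\|_{H^1}^2ds\to0 .
\]
\end{theorem}

For time independent weak solutions, the argument also covers three dimensions.

\begin{theorem}\label{main3}
Let $d=2$ or $3$ and assume \eqref{gamma}. There are $\ep_0$, $C$ and $N$, depending only on the data, such that for $\ep<\ep_0$ every steady weak solution is strong and satisfies
\[
\|u\|_{H^3}+\ep^{-2}\|\rho-1\|_{H^2}\le C .
\]
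Two steady weak solutions with the same $P_Nu$ coincide.
\end{theorem}

Let us describe the difficulties and the origin of the tools. A weak solution cannot be differentiated. We therefore construct a strong solution, driven by an additional finite dimensional feedback, which approaches it exponentially fast. Letting the starting time tend to $-\infty$ shows that an entire weak solution is itself strong. The feedback is of the nudging type of Azouani, Olson and Titi \cite{AOT}. Regular nudged solutions were used to follow weak solutions of incompressible systems in \cite{BP,BB}.

The distance between the two solutions is controlled by the relative energy inequality of \cite{FJN}. Since the Reynolds number is large, viscosity does not absorb the stretching term as it does in \cite{CJ2023}. The feedback can absorb its solenoidal part. A feedback on the sound waves, however, would oscillate at frequency $\ep^{-1}$ and spoil the bounds in \eqref{N}. The key point is that the acoustic part of the stretching term is, up to small errors, the time derivative of a quantity of size $\ep\cE$ (Lemma \ref{acoustic}). The algebra behind this is familiar from the averaging of fast waves \cite{Schochet,LM,Danchin}. We turn it into a corrector for the relative energy which is compatible with non-slip walls and weak solutions.

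For the higher derivatives of the density we use the Cosserat spectrum of the Lam\'e operator \cite{Mikhlin}, which replaces the separate tangential and normal estimates of \cite{MN,CJ2023}. For the dimension we measure volumes in a time dependent inner product, a device due to Ghidaglia \cite{G1988}. Our inner product is chosen so that the density is damped at a rate proportional to $\mu\Gr$.

Section 2 contains elliptic estimates and the equations for the difference of two solutions. The estimates uniform in time and Mach number are derived in Section 3. Section 4 completes the proofs of the theorems.

\section{Preliminaries}

By \eqref{gamma} we can fix an exponent $\gamma_0\in(d/2,\min\{\gamma,2\})$, close to $d/2$, such that
\[
\kappa:=\frac{\gamma_0-1}{\gamma_0(\gamma-1)}<\frac12 .
\]
Put $q=2\gamma_0/(\gamma_0-1)$. Then $q>4$, and $q<6$ if $d=3$. H\"older's and Sobolev's inequalities give, for a sufficiently large finite $\ell\ge q$ which we also fix,
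\begin{equation}\label{Holder}
\int|\varrho\,a\,b|\le\|\varrho\|_{\gamma_0}\|a\|_q\|b\|_q,\qquad
\int|\varrho\,a\,b\,c|\le C\|\varrho\|_{\gamma_0}\|a\|_{H^1}\|b\|_{H^1}\|c\|_\ell .
\end{equation}
We shall also use $H^1\subset L^q$, $H^2\cdot H^m\subset H^m$ for $m=0,1,2$, and
\[
\|a\|_4\le C\|a\|^{1/4}\|a\|_{H^1}^{3/4},\qquad \|a\|_\infty\le C\|a\|^{1/4}\|a\|_{H^2}^{3/4}.
\]

\subsection{Some elliptic estimates}

\begin{lemma}\label{elliptic}
Let $m\ge0$ be an integer.

\noindent{\rm(1)} If $\lambda'\in\mathbb C$ and $\operatorname{Re}(\mu+\lambda')>0$, then $\mu\Delta+\lambda'\nabla\dv$ is an isomorphism from $H^{m+1}\cap H^1_0$ onto $H^{m-1}$.

\noindent{\rm(2)} Let $1<a<\infty$, $F\in W^{m-1,a}$ and $\varphi\in W^{m,a}$. The problem
\[
-\Delta z+\nabla\pi=F,\qquad\dv z=\varphi-\av\varphi,\qquad z|_{\pt\Omega}=0,\qquad\av\pi=0
\]
has a unique solution, and $\|z\|_{W^{m+1,a}}+\|\pi\|_{W^{m,a}}\le C(\|F\|_{W^{m-1,a}}+\|\varphi\|_{W^{m,a}})$.
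\end{lemma}

\begin{proof}
In (1), the form $\mu\|\curl z\|^2+(\mu+\lambda')\|\dv z\|^2$ has coercive real part on $H^1_0$. The Lax--Milgram lemma and the regularity theory for strongly elliptic systems \cite[Chapter 4]{McLean} apply. For (2), see \cite[Chapter IV]{Galdi}.
\end{proof}

Let $B\varphi$ be the field $z$ in (2) with $F=0$. Then
\begin{equation}\label{B}
\|B\varphi\|_{W^{1,a}}\le C\|\varphi\|_a,\qquad\|B\varphi\|_a\le C\|\varphi\|_{(W^{1,a'})^*},\qquad C=C(\Omega,a).
\end{equation}
The second bound follows from $\int B\varphi\cdot F=-\int\varphi\,\pi_F$, where $\pi_F$ is the pressure in (2) for the force $F$ and zero divergence. It extends $B$ to $(W^{1,a'})^*$.

Put $\nu=\mu+\lambda$ and $|\pi|_m=\|\nabla\pi\|_{H^{m-1}}$. For $\pi\in L^2$, define
\begin{equation}\label{S}
S\pi=\pi-\nu\dv z,\qquad\text{where }Lz=\nabla\pi,\quad z\in H^1_0 .
\end{equation}
The operator $S$ is bounded on each $H^m$ and fixes the constants.

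\begin{lemma}\label{Cosserat}
There is an integer $J$ such that $|S^J\pi|_m\le\frac12|\pi|_m$ for $m=1,2$. Moreover, for $U\in H^3\cap H^1_0$ and $1\le j\le J$,
\begin{equation}\label{comm}
\big\|[U\cdot\nabla,S^j]\pi\big\|_{H^2}\le C\|U\|_{H^3}\|\pi\|_{H^2}.
\end{equation}
\end{lemma}

\begin{proof}
We claim that $\zeta-S$ is invertible on the complex space $H^m/\mathbb C$ whenever $|\zeta|\ge1$. The equation $(\zeta-S)\pi=\varphi$ reads $(\zeta-1)\pi+\nu\dv z=\varphi$. For $\zeta=1$ this is, modulo constants, a Stokes problem with pressure $\pi-\lambda\dv z$, and Lemma \ref{elliptic}(2) applies. For $\zeta\ne1$ it is equivalent to
\[
\mu\Delta z+\Big(\lambda+\frac{\nu}{\zeta-1}\Big)\nabla\dv z=\frac{\nabla\varphi}{\zeta-1},\qquad\pi=\frac{\varphi-\nu\dv z}{\zeta-1}.
\]
Since $\operatorname{Re}(\zeta-1)^{-1}\ge-\frac12$, Lemma \ref{elliptic}(1) applies. Thus the spectral radius of $S$ on $H^m/\mathbb C$ is less than one, which gives $J$.

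Let $z$ be as in \eqref{S}, and let $\tilde z\in H^1_0$ solve $L\tilde z=\nabla(U\cdot\nabla\pi)$. Then
\[
[U\cdot\nabla,S]\pi=\nu\dv(\tilde z-U\cdot\nabla z)+\nu\,\pt_iU_j\,\pt_jz_i .
\]
The field $\tilde z-U\cdot\nabla z$ vanishes on $\pt\Omega$. Its image under $L$ is a sum of products of the types $\nabla U\nabla\pi$, $\nabla U\nabla^2z$ and $\nabla^2U\nabla z$, each bounded in $H^1$ by $C\|U\|_{H^3}\|\pi\|_{H^2}$. Lemma \ref{elliptic}(1) yields \eqref{comm} for $j=1$. The general case follows from $[U\cdot\nabla,S^j]=\sum_{i<j}S^{j-1-i}[U\cdot\nabla,S]S^i$.
\end{proof}

We also need the classical regularity of incompressible flows.

\begin{lemma}\label{incomp}
Let $v\in L^\infty(\R;L^2)\cap L^2_{loc}(\R;H^1_0)$ be a weak solution of \eqref{INS}. If $d=3$, assume that $v$ is steady. Then, with a constant $M$ depending only on $\Omega$, $\mu$ and $f$,
\[
\sup_\R\big(\|v\|_{H^2}+\|v_t\|\big)+\ul{\|v\|_{H^3}+\|v_t\|_{H^1}+\|\nabla\Pi\|_{H^1}}\le M .
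\]
If $d=2$, then $v(t)\in\cA_0$ for all $t$.
\end{lemma}

\begin{proof}
For $d=2$, the estimates of $\|v\|$, $\|\nabla v\|$, $\|v_t\|$ and $\ul{\|\nabla v_t\|}$ by the uniform Gronwall lemma, and the description of $\cA_0$, are in \cite[Chapters III and IV]{Temam}. The other bounds then follow from Lemma \ref{elliptic}(2). For steady solutions, see \cite[Chapter IX]{Galdi}.
\end{proof}

\subsection{System of equations for the difference}

From now on we also consider \eqref{CNS} with $f$ replaced by a force in $L^2_{loc}(I;H^1)$. Let $(\rho,u)$ be a weak solution with force $h$, and let $(r,U)$ be a strong solution with force $h+g$. Set
\[
\sigma=\rho-r,\qquad w=u-U,\qquad\cE=\cE(\rho,u|r,U),\qquad\dot U=U_t+U\cdot\nabla U .
\]

By convexity, $E$ is lower semicontinuous in $t$. By \eqref{energy}, it agrees almost everywhere with a right continuous function $e\ge E$ of locally bounded variation. We call $t$ a \emph{regular time} if $E(t)=e(t)$. The difference $\cE-E$ is affine in $(\rho,\rho u)$ and hence continuous in $t$. Therefore $\cE$ is lower semicontinuous, and its essential right limit $\cE(t+)$ equals $\cE(t)$ at regular times.

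\begin{lemma}\label{identities}
In $\mathcal D'(I)$ we have
\begin{equation}\label{REI}
\cE'+D(w,w)\le-\int\rho(w\cdot\nabla U)\cdot w-\frac{\gamma-1}{\ep^2}\int H(\rho|r)\dv U-\int\frac\sigma rLU\cdot w-\int\rho g\cdot w .
\end{equation}
If, locally in time, $\Phi\in L^\infty W^{1,\ell}_0$, $\Phi_t\in L^2L^q$ and $\dv\Phi\in L^\infty L^\infty$, then
\begin{equation}\label{mom}
\frac d{dt}\int\rho w\cdot\Phi=\ep^{-2}\int\big(p(\rho)-p(r)\big)\dv\Phi+\int\rho w\cdot\Phi_t+\cR(\Phi),
\end{equation}
where
\[
\cR(\Phi)=\int\rho(u\cdot\nabla\Phi)\cdot w-\int\rho(w\cdot\nabla U)\cdot\Phi-D(w,\Phi)-\int\sigma(\dot U-h)\cdot\Phi-\int rg\cdot\Phi .
\]
\end{lemma}

\begin{proof}
Locally in time, $\rho u\in L^\infty L^{q'}$, $\rho u\otimes u\in L^\infty L^1\cap L^1L^{\ell'}$ and $p(\rho)\in L^\infty L^1$. Mollify the momentum equation in time. At each time the gradient of the mollified pressure lies in $W^{-1,\ell'}$. By de Rham's theorem this pressure lies in $L^{\ell'}$, and the mollified equation can be tested with any element of $W^{1,\ell}_0$. Removing the mollification, we see that $\Phi$ is an admissible test function. So is $U$, since $\nabla U\in L^2L^\infty$. By density, the continuity equation can be tested with any function in $L^2W^{1,q}$ whose time derivative is in $L^2L^q$.

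To get \eqref{mom}, test the momentum equation with $\Phi$. Then subtract the continuity equation tested with $U\cdot\Phi$, and the momentum equation of $(r,U)$ tested with $\Phi$.

For \eqref{REI} we follow \cite{FJN}. Put $\varpi=r^{\gamma-1}/(\gamma-1)$. Test the momentum equation with $U$ and the continuity equation with $\frac12|U|^2-\ep^{-2}\varpi$. Together with \eqref{energy}, this gives
\begin{align*}
\cE'+D(u,w)\le{}&\int\rho(h-\dot U-w\cdot\nabla U)\cdot w\\
&-\ep^{-2}\int\Big(\sigma(\varpi_t+U\cdot\nabla\varpi)+\rho w\cdot\nabla\varpi+\big(p(\rho)-p(r)\big)\dv U\Big).
\end{align*}
Now insert $\dot U=r^{-1}LU-\ep^{-2}\nabla\varpi+h+g$ and $\varpi_t+U\cdot\nabla\varpi=-p'(r)\dv U$.
\end{proof}

The dissipation of the density will come from the following test field. Fix a smooth nondecreasing $\chi$ with $\chi(z)\le z$, $\chi(z)=z$ for $z\le2$, and $\chi(z)=3$ for $z\ge4$. Put
\begin{equation}\label{Phi}
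\beta=\chi(\rho)-r,\qquad\Phi=B\beta .
\end{equation}
If $\frac12\le r\le\frac32$, then $|\beta|\le3$ and, with constants depending only on $\gamma$,
\begin{equation}\label{equiv}
H(\rho|r)\asymp\sigma^2\mathbf 1_{\{\rho\le2\}}+\rho^\gamma\mathbf 1_{\{\rho>2\}}\asymp\big(p(\rho)-p(r)\big)\beta .
\end{equation}
By \eqref{renorm}, $\beta_t=-\dv(\chi(\rho)w+\beta U)-(\rho\chi'(\rho)-\chi(\rho))\dv u$. Since $W^{1,q'}\subset L^2$, it follows from \eqref{B} that
\begin{equation}\label{Phit}
\|\Phi_t\|_a\le C(\Omega,a)\big(\|w\|_a+\|\beta U\|_a+\|\mathbf 1_{\{\rho>2\}}\dv u\|\big),\qquad a=2,q.
\end{equation}
In particular, $\Phi$ is admissible in \eqref{mom}.

We end this section with the local existence theorem.

\begin{proposition}\label{local}
Let $r_0\in H^2$ with $\inf r_0>0$ and $\av{r_0}=1$, and let $U_0\in H^2\cap H^1_0$. Let the force $h$ satisfy $h\in L^2(0,1;H^1)$ and $h_t\in L^2(0,1;L^2)$. Then there is a unique strong solution with initial value $(r_0,U_0)$ on some interval $[0,T]$, and
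\[
r,U\in C([0,T];H^2),\qquad r_t\in C([0,T];H^1),\qquad U_t\in C([0,T];L^2).
\]
For fixed $\ep$, the time $T$ is bounded below in terms of $\inf r_0$ and the norms of $r_0$, $U_0$, $h$ and $h_t$.
\end{proposition}

\begin{proof}
See Valli \cite[Section 2]{Valli}. The proof for $d=3$ applies to $d=2$ as well.
\end{proof}

\section{Uniform estimates}

All constants may depend on the data, but never on $\ep$ or on the length of the time interval. For $M>0$, put
\[
\mathcal B_M=\{v\in H^2\cap H^1_0:\ \dv v=0,\ \|v\|_{H^2}\le M\},\qquad\mathcal D_M(t)=\inf_{v\in\mathcal B_M}\cE\big(\rho(t),u(t)|1,v\big).
\]
The goal of this section is to show that a weak solution which stays near $\mathcal B_M$ is exponentially close to a strong one. Both $d=2$ and $d=3$ are allowed.

\begin{proposition}\label{shadow}
For any $R,M>0$ there are positive constants $\delta_1,\ep_1,\Lambda,C,c$ with the following property. Let $\ep<\ep_1$, and let $(\rho,u)$ be a weak solution of \eqref{CNS} on an open interval containing $[t_0,\infty)$, where $t_0$ is a regular time. Suppose that
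\[
E(t)\le R,\qquad\mathcal D_M(t)<\delta_1\qquad\text{for all }t\ge t_0 .
\]
Then there is a strong solution $(r,U)$ on $[t_0,\infty)$, with a force $f+g$, such that $\cN_{[t_0,\infty)}(r,U)\le\Lambda$ and
\begin{equation}\label{track}
\cE(\rho,u|r,U)(t)+\|g(t)\|_{H^1}^2+\int_t^{t+1}\|\nabla(u-U)\|^2ds\le Ce^{-c(t-t_0)},\qquad t\ge t_0 .
\end{equation}
\end{proposition}

The proof rests on Lemmas \ref{stability}--\ref{high} and is given in Subsection \ref{construction}.

\subsection{Basic energy estimates}

We begin with an absorbing set which is independent of $\ep$. The argument follows \cite{FPabs}.

\begin{lemma}\label{absorb}
There is $R$, depending only on the data, such that every weak solution of \eqref{CNS} on an open interval containing $[t_1,\infty)$ satisfies $E(t)\le R$ for $t\ge t_1+e(t_1)+1$. In particular, entire solutions satisfy $E\le R$ on $\R$.
\end{lemma}

\begin{proof}
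Fix $t$ and put $A=1+e(t)$. Since $|\int\rho f\cdot u|\le C\|\sqrt\rho\,u\|$, inequality \eqref{energy} gives
\begin{equation}\label{abs1}
e(s)\le CA,\qquad e(t+1)\le e(s)+CA^{1/2}\qquad\text{for }s\in[t,t+1].
\end{equation}
On this interval, interpolation between $L^1$ and $L^\gamma$ gives $\|\rho\|_{\gamma_0}\le CA^\kappa$. Hence $\|\sqrt\rho\,u\|^2\le CA^\kappa\|\nabla u\|^2$.

Suppose that $e(t+1)>e(t)-1$, and let $X=\int_t^{t+1}\|\nabla u\|^2ds$. By \eqref{energy}, $\mu X\le1+CA^{\kappa/2}X^{1/2}$, so $X\le CA^\kappa$. Use \eqref{mom} and \eqref{Phi} with $(r,U)=(1,0)$ and $g=-f$. We have $\av\beta\le0$ and $\int(p(\rho)-p(1))\ge0$. Therefore \eqref{equiv} gives
\[
\int\big(p(\rho)-p(1)\big)\dv\Phi\ge c\int H(\rho|1).
\]
Moreover, $\|\Phi\|_\infty+\|\nabla\Phi\|_\ell\le C$ and $\|\Phi_t\|_q\le C\|\nabla u\|$. By \eqref{Holder},
\[
\ep^{-2}\int_t^{t+1}\!\!\int H(\rho|1)\,ds\le C\big(A^{1/2}+A^\kappa X+X^{1/2}\big).
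\]
Adding the kinetic energy, we get $\int_t^{t+1}e\,ds\le C(A^{1/2}+A^{2\kappa})$. By \eqref{abs1}, $A-2\le C(A^{1/2}+A^{2\kappa})$. As $2\kappa<1$, this forces $A\le A_0$ for a constant $A_0$.

Thus, for every $t$, either $e(t+1)\le e(t)-1$ or $e(t)\le A_0$. The second alternative occurs at $t=t_1+n$ for some integer $0\le n\le e(t_1)+1$. By \eqref{abs1} and induction, $e\le C(1+A_0)$ at all later times of this form. One more application of \eqref{abs1} covers the intermediate times.
\end{proof}

We return to the pair $(\rho,u)$, $(r,U)$ of Subsection 2.2. In the next two lemmas we assume that, for some $\Theta\ge1$,
\begin{equation}\label{H}
E\le\Theta\ \text{ and }\ \|h\|_{H^1}\le\Theta\ \text{ on }I,\qquad\cN_I(r,U)\le\Theta .
\end{equation}
The constants $C$ and the required smallness of $\ep$ may depend on $\Theta$. Put
\[
k(t)=1+\|U\|_{H^3}+\|U_t\|_{H^1},\qquad\text{so that}\quad\ul k\le C,\quad\|\nabla U\|_\infty+\|\dot U-h\|_{H^1}\le Ck .
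\]
We have $\|r-1\|_\infty\le C\ep\le\frac12$, and $\cE\le C$ by \eqref{equiv}. Since $\gamma_0\le\min\{\gamma,2\}$, \eqref{equiv} also gives
\begin{equation}\label{small}
\|\sigma\|_{\gamma_0}+\|\beta\|+|\{\rho>2\}|^{1/2}\le C\ep\cE^{1/2},\qquad\|\rho-1\|_{\gamma_0}\le C\ep .
\end{equation}
From $r\dv U=-r_t-U\cdot\nabla r$ and interpolation,
\begin{equation}\label{divU}
\|\dv U\|\le C\ep,\qquad\|\dv U\|_\infty\le C\ep^{1/4}k .
\end{equation}
Finally, for a fixed field $\psi\in C^\infty(\overline\Omega)$ vanishing on $\pt\Omega$, the Cauchy--Schwarz inequality and \eqref{small} give
\begin{equation}\label{Rpsi}
|\cR(\psi)|\le C_\psi\big(\|\nabla w\|+k\cE^{1/2}+\|g\|\big).
\end{equation}

The following lemma expresses that a slowly varying, almost solenoidal flow does not amplify sound.

\begin{lemma}\label{acoustic}
Assume \eqref{H}. Let $V$ vanish on $\pt\Omega$ and satisfy $\|V\|_{H^1}+\|V_t\|+\ep^{-1}\|\dv V\|\le\Theta$ on $I$. For each $\eta>0$ there is a locally absolutely continuous function $\cJ$, vanishing at the times when $V=0$, such that $|\cJ|\le C_\eta\ep\cE$ and
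\[
\Big|\cJ'-\int(Qw\cdot\nabla V)\cdot Qw\Big|\le\eta\|\nabla w\|^2+C_\eta\ep\big(\|\nabla w\|^2+k\cE+\|g\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $\phi_j$ be the orthonormal nonconstant Neumann eigenfunctions, $-\Delta\phi_j=\omega_j^2\phi_j$ with $0<\omega_1\le\omega_2\le\cdots$. Then
\[
Qw=\sum_jb_j\,\omega_j^{-1}\nabla\phi_j,\qquad b_j=\omega_j^{-1}\int w\cdot\nabla\phi_j=-\omega_j^{-1}\int\phi_j\dv w .
\]
Put $\phi=\sum_{j\le n}b_j\omega_j^{-1}\phi_j$. Then $\|Qw-\nabla\phi\|\le\omega_n^{-1}\|\dv w\|$. By regularity for the Neumann problem, $\|Qw\|_{H^1}+\|\nabla\phi\|_{H^1}\le C\|\dv w\|$. Hence $\|Qw-\nabla\phi\|_4\le C\omega_n^{-1/4}\|\nabla w\|$, and we can fix $n=n(\eta,\Theta)$ so that
\begin{equation}\label{ac1}
\Big|\int(Qw\cdot\nabla V)\cdot Qw-\int(\nabla\phi\cdot\nabla V)\cdot\nabla\phi\Big|\le\frac\eta2\|\nabla w\|^2 .
\end{equation}
All indices below are at most $n$. The coefficients $d_{ij}=\int\phi_i\,V\cdot\nabla\phi_j$ satisfy $|d_{ij}|+|d_{ij}'|\le C_n$ and $|d_{ij}+d_{ji}|\le C_n\ep$. Integration by parts gives
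\begin{equation}\label{ac2}
\begin{aligned}
\int(\nabla\phi\cdot\nabla V)\cdot\nabla\phi&=-\int\Delta\phi\;V\cdot\nabla\phi+\frac12\int|\nabla\phi|^2\dv V\\
&=\sum_{i,j}d_{ij}\frac{\omega_i}{\omega_j}b_ib_j+O(\ep)\|\nabla w\|^2 .
\end{aligned}
\end{equation}

The fields $\nabla\phi_j$ do not vanish on the wall, so we modify them. The field $\omega_j^{-1}\nabla\phi_j+\omega_jB\phi_j$ is solenoidal and has zero normal trace. It is therefore an $L^2$ limit of solenoidal fields in $C_c^\infty(\Omega)$. Consequently, for each $\eta'>0$ there are $\psi_j\in C^\infty(\overline\Omega)$ with
\[
\psi_j|_{\pt\Omega}=0,\qquad\dv\psi_j=-\omega_j\phi_j,\qquad\|\psi_j-\omega_j^{-1}\nabla\phi_j\|\le\eta' .
\]
Set $a_j=\ep^{-1}\int\sigma\phi_j$ and $m_j=\int\rho w\cdot\psi_j$. By \eqref{small},
\begin{equation}\label{ac3}
|a_j|+|m_j|\le C\cE^{1/2},\qquad|m_j-b_j|\le\eta'\|w\|+C\ep\|\nabla w\| .
\end{equation}
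Here and below, $C$ and the $O$-terms may depend on $n$ and $\eta'$. Also,
\[
\|p(\rho)-p(r)-\sigma\|_1\le C\int H(\rho|r)+C\|r-1\|_\infty\|\sigma\|_1\le C\ep^2\cE^{1/2}.
\]
The continuity equations, \eqref{mom} and \eqref{Rpsi} thus yield
\begin{align*}
\ep a_j'&=\int(\rho w+\sigma U)\cdot\nabla\phi_j=\omega_jb_j+O(\ep)\big(\|\nabla w\|+\cE^{1/2}\big),\\
\ep m_j'&=-\omega_ja_j+O(\ep)\big(\|\nabla w\|+k\cE^{1/2}+\|g\|\big).
\end{align*}
Define $\cJ=\ep\sum_{i,j}d_{ij}\omega_j^{-1}a_im_j$. Then $|\cJ|\le C\ep\cE$, and
\[
\cJ'=\sum_{i,j}d_{ij}\frac{\omega_i}{\omega_j}b_im_j-\sum_{i,j}d_{ij}a_ia_j+O(\ep)\big(\|\nabla w\|^2+k\cE+\|g\|^2\big).
\]
The second sum is $O(\ep)\cE$, because $d_{ij}+d_{ji}=O(\ep)$. By \eqref{ac3}, replacing $m_j$ by $b_j$ in the first sum costs at most $(C_n\eta'+C\ep)\|\nabla w\|^2$, where $C_n$ does not depend on $\eta'$. Take $\eta'=\eta/(2C_n)$ and compare with \eqref{ac1} and \eqref{ac2}.
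\end{proof}

We can now prove the basic estimate for the difference of two solutions.

\begin{lemma}\label{stability}
There are $c_0\in(0,1)$ and $C_0\ge1$, depending only on $\Omega,\mu,\gamma$, with the following property. For each $\Lambda_1$ there are $N$ and $K\ge1$, depending only on $\Omega,\mu,\Lambda_1$, such that if \eqref{H} holds, $\|\nabla U\|\le\Lambda_1$ on $I$, and $\ep$ is small in terms of $\Theta$ and $\Lambda_1$, then
\begin{equation}\label{diffineq}
\cF'+2c_0\cF+c_0\|\nabla w\|^2\le\cG+C\ep^\alpha k^2\cF\qquad\text{in }\mathcal D'(I).
\end{equation}
Here $\cF$ is a function with $\frac12\cE\le\cF\le2\cE$, $\alpha=\min\{1/4,2/\ell\}$, and
\[
\cG=K\min\big\{\|P_Nw\|^2,\|P_N(\rho w)\|^2\big\}-\int\rho g\cdot w+\ep^{1/2}\|g\|^2 .
\]
Moreover, for $t_0<t$ and $I_t=(\max\{t_0,t-1\},t)$,
\begin{equation}\label{intineq}
\cE(t)+\int_{I_t}\|\nabla w\|^2ds\le C_0e^{-c_0(t-t_0)}\cE(t_0+)+C_0\int_{t_0}^te^{-c_0(t-s)}\max\{\cG(s),0\}\,ds .
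\end{equation}
\end{lemma}

\begin{proof}
Let $\Err$ denote any quantity bounded by $C\ep^\alpha(\|\nabla w\|^2+k^2\cE)+C\ep\|g\|^2$.

\emph{Step 1: the relative energy.} By \eqref{divU}, \eqref{Holder} and \eqref{small}, the second and third terms on the right of \eqref{REI} are bounded by $C\ep^{1/4}k\cE$ and $C\ep k\cE^{1/2}\|\nabla w\|$. Both are $\Err$.

In the first term we may replace $\rho$ by $1$. Indeed, $|\rho-1|\le\rho$ on $\{\rho\ge\frac12\}$, while $|\{\rho<\frac12\}|\le C\ep^2$. Hence
\[
\int|\rho-1||\nabla U||w|^2\le Ck\|\sqrt\rho\,w\|\Big(\int|\rho-1||w|^2\Big)^{1/2}+C\ep^{1/2}\|\nabla U\|_4\|w\|_4^2=\Err .
\]
Since $P$ and $Q$ are bounded on $H^1$,
\begin{align*}
\Big|\int(w\cdot\nabla U)\cdot w-\int(Qw\cdot\nabla U)\cdot Qw\Big|&\le C(\Omega)\Lambda_1\|Pw\|^{1/4}\|\nabla w\|^{7/4}\\
&\le\frac\mu8\|\nabla w\|^2+\frac K2\|Pw\|^2,
\end{align*}
which fixes $K$. The map $P:H^1_0\to L^2$ is compact and $P_N\to P$ strongly. We can therefore fix $N$ so that $K\|(P-P_N)w\|^2\le\frac\mu4\|\nabla w\|^2$ for all $w\in H^1_0$. In view of \eqref{divU}, Lemma \ref{acoustic} applies to $V=U$ with a larger $\Theta$. Taking $\eta=\mu/4$, we obtain
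\begin{equation}\label{step1}
(\cE+\cJ)'+\frac\mu2\|\nabla w\|^2\le\frac K2\|P_Nw\|^2-\int\rho g\cdot w+\Err .
\end{equation}
Note also that $\|P_Nw-P_N(\rho w)\|\le C\ep\|\nabla w\|$.

\emph{Step 2: the density.} Take $\Phi$ from \eqref{Phi}. By \eqref{B}, \eqref{small} and $|\beta|\le3$,
\[
\|\Phi\|_{H^1}\le C\ep\cE^{1/2},\qquad\|\nabla\Phi\|_\ell\le C\ep^{2/\ell},\qquad\Big|\int\rho w\cdot\Phi\Big|\le C\ep\cE .
\]
We have $|\av\beta|=|\av{\chi(\rho)-\rho}|\le C\int H(\rho|r)$ and $\|p(\rho)-p(r)\|_1\le C\ep$. So \eqref{equiv} gives, for small $\ep$,
\[
\int\big(p(\rho)-p(r)\big)\dv\Phi\ge c_1\int H(\rho|r),\qquad c_1=c_1(\gamma).
\]
By \eqref{Phit} and \eqref{small}, $\|\Phi_t\|\le C(\Omega)\|\nabla w\|+C\ep k\cE^{1/2}$ and $\|\Phi_t\|_q\le C(\|\nabla w\|+k)$. Writing $\rho=r+\sigma$, we get
\[
\Big|\int\rho w\cdot\Phi_t\Big|\le\frac32\|w\|\|\Phi_t\|+\|\sigma\|_{\gamma_0}\|w\|_q\|\Phi_t\|_q\le c_2\|\nabla w\|^2+\Err,\qquad c_2=c_2(\Omega).
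\]
For the first term of $\cR(\Phi)$, write $\rho u=\rho w+rU+\sigma U$. Then \eqref{Holder} gives
\begin{align*}
\Big|\int\rho(u\cdot\nabla\Phi)\cdot w\Big|\le{}&C\|\nabla w\|^2\|\nabla\Phi\|_\ell+C\|w\|\|\nabla\Phi\|\\
&+C\|\sigma\|_{\gamma_0}\|\nabla w\|\|\nabla\Phi\|_\ell=\Err .
\end{align*}
The remaining terms of $\cR(\Phi)$ are bounded by
\[
C\big(k\|\nabla w\|+k\|\sigma\|_{\gamma_0}+\|g\|\big)\|\Phi\|_{H^1}=\Err .
\]
Thus \eqref{mom} yields
\begin{equation}\label{step2}
\frac d{dt}\int\rho w\cdot\Phi\ge c_1\ep^{-2}\int H(\rho|r)-c_2\|\nabla w\|^2-\Err .
\end{equation}

\emph{Step 3: conclusion.} Set $\cF=\cE+\cJ-\frac{\mu}{4c_2}\int\rho w\cdot\Phi$. Then $|\cF-\cE|\le C\ep\cE$. Since $\int\rho|w|^2\le(C(\Omega)+C\ep)\|\nabla w\|^2$, the inequalities \eqref{step1} and \eqref{step2} give \eqref{diffineq} for small $\ep$.

For small $\ep$ we also have $C\ep^\alpha\int_s^tk^2\le c_0(t-s+1)$ for all $s<t$. Gronwall's lemma gives \eqref{intineq} for almost every $t$, and lower semicontinuity extends it to all $t$.
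\end{proof}

\subsection{Estimates for the time derivatives}

Fix $M$, and take $N$ and $K$ from Lemma \ref{stability} with $\Lambda_1=M+1$. In this subsection and the next, $(r,U)$ is a solution on $[0,T]$ in the class of Proposition \ref{local}. Its force is $f+g$, and its initial value is $(1,v_0)$ with $v_0\in\mathcal B_M$. We make the a priori assumption
\begin{equation}\label{boot}
\sup_{[0,T]}\|g\|_{H^1}+\ul{\|g_t\|}\le1,\qquad\sup_{[0,T]}\|\nabla U\|\le M+1,\qquad\cN_{[0,T]}(r,U)\le2\Lambda,
\end{equation}
where $\Lambda$ is still to be chosen. We write $C_1$ for constants that depend only on $M$ and the data, and \emph{not} on $\Lambda$. The constants $C$ and the smallness of $\ep$ may depend on $\Lambda$. In particular, we may assume that $\frac12\le r\le\frac32$ and $\|r-1\|_{H^2}\le1$.

\begin{lemma}\label{time}
If \eqref{boot} holds and $\ep$ is small, then
\[
\sup_{[0,T]}\big(\|U_t\|+\ep^{-1}\|r_t\|\big)+\ul{\|U_t\|_{H^1}}\le C_1 .
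\]
\end{lemma}

\begin{proof}
For small $\delta>0$, apply Lemma \ref{stability} on $(0,T-\delta)$ to $(r,U)$ and its translate $(\rho,u)=(r,U)(\cdot+\delta)$. The forces differ by $\tilde g=g-g(\cdot+\delta)$, and $\ul{\|\tilde g\|}\le\delta$. The pressure does not appear in
\[
\frac d{dt}\int rU\cdot e_j=\int\big(rU\otimes U:\nabla e_j-\mu\nabla U:\nabla e_j+r(f+g)\cdot e_j\big),
\]
so $\|\pt_tP_N(rU)\|\le C_1$. Since $\rho w=\rho u-rU-\sigma U$, it follows that
\[
\|P_N(\rho w)\|\le C_1\delta+C\ep\cE^{1/2}.
\]
Hence $\cG\le C_1\delta^2+C\ep^2\cE+2\|\tilde g\|\cE^{1/2}+\|\tilde g\|^2$. Let $Z$ be the supremum in $t$ of the left side of \eqref{intineq} with $t_0=0$. Then
\[
Z\le C_0\cE(0)+C_1\delta^2+C_1\delta Z^{1/2}+C\ep^2Z,
\]
and so $Z\le C_1(\cE(0)+\delta^2)$.

At $t=0$ we have $r_t=0$ and $U_t=\mu\Delta v_0-v_0\cdot\nabla v_0+f+g(0)$. As $r$ and $U$ are $C^1$ with values in $L^2$, we get $\lim_{\delta\to0}\delta^{-2}\cE(0)\le C_1$. Dividing the bound for $Z$ by $\delta^2$ and letting $\delta\to0$ proves the lemma.
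\end{proof}

\subsection{Estimates for high order derivatives}

\begin{lemma}\label{high}
If \eqref{boot} holds and $\ep$ is small, then $\cN_{[0,T]}(r,U)\le C_1$.
\end{lemma}

\begin{proof}
Put $\pi=\ep^{-2}(p(r)-p(1))$, $F=r(f+g-\dot U)$ and $D_t=\pt_t+U\cdot\nabla$. The equations become
\begin{equation}\label{pieq}
-LU+\nabla\pi=F,\qquad\ep^2D_t\pi+\dv U=-\gamma\ep^2\pi\dv U .
\end{equation}
Let $m\in\{1,2\}$. Since $\nabla r=\ep^2r^{1-\gamma}\nabla\pi$ and $\av r=1$,
\begin{equation}\label{rpi}
\|r-1\|_{H^m}\le C_1\ep^2|\pi|_m,\qquad\ep^2\|\pi\|_{H^2}\le C_1\|r-1\|_{H^2}.
\end{equation}
We have $\|U\cdot\nabla U\|_{H^{m-1}}\le C_1\|U\|_{H^1}\|U\|_{W^{m,4}}$, and the embedding $H^{m+1}\subset W^{m,4}$ is compact. Together with Lemma \ref{elliptic}, this gives, for every $\eta>0$,
\begin{equation}\label{UF}
\begin{aligned}
\|U\|_{H^{m+1}}&\le C_1\big(\|F\|_{H^{m-1}}+|\pi|_m\big),\\
\|F\|_{H^{m-1}}&\le\eta\|U\|_{H^{m+1}}+C_1(\eta)\big(1+\|U_t\|_{H^{m-1}}\big).
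\end{aligned}
\end{equation}

Let $W\in H^1_0$ solve $-LW=F$. By \eqref{S}, $\dv U=\nu^{-1}(\pi-S\pi)+\dv W$. Applying $S^j$ to the second equation in \eqref{pieq}, we find that $\pi_j=S^j\pi$ satisfies
\[
\ep^2D_t\pi_j+\nu^{-1}\pi_j=\nu^{-1}\pi_{j+1}-S^j\big(\dv W+\gamma\ep^2\pi\dv U\big)+\ep^2[U\cdot\nabla,S^j]\pi .
\]
The right side lies in $L^2H^2$, and $U$ vanishes on $\pt\Omega$. The usual $H^m$ estimate for transport equations and \eqref{comm} give, for $0\le j<J$,
\[
\ep^2\frac d{dt}|\pi_j|_m+\nu^{-1}\big(|\pi_j|_m-|\pi_{j+1}|_m\big)\le C_1\|F\|_{H^{m-1}}+C_1\ep^2\|U\|_{H^3}\|\pi\|_{H^2}.
\]
Let $Y_m=\sum_{j<J}|\pi_j|_m$, so that $|\pi|_m\le Y_m\le C_1|\pi|_m$ and $Y_m(0)=0$. When we sum over $j$, the differences add up to $|\pi|_m-|S^J\pi|_m$, which is at least $\frac12|\pi|_m$ by Lemma \ref{Cosserat}. Thus, with $c>0$ depending only on the data,
\begin{equation}\label{Y}
\ep^2Y_m'+cY_m\le C_1\|F\|_{H^{m-1}}+C_1\ep^2\|U\|_{H^3}\|\pi\|_{H^2}.
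\end{equation}
For $a\ge0$, the function $a^*(t)=\ep^{-2}\int_0^te^{-c(t-s)/\ep^2}a(s)\,ds$ satisfies
\begin{equation}\label{kernel}
\sup a^*\le C_1\sup a,\qquad\ul{a^*}+\ep\sup a^*\le C_1\ul a ,
\end{equation}
by the Minkowski and Cauchy--Schwarz inequalities.

Take $m=2$. By \eqref{boot} and \eqref{rpi}, the $\ul{\cdot}$ norm of the last term in \eqref{Y} is at most $C\ep\le1$. Hence
\[
\ul{Y_2}+\ep\sup Y_2\le C_1\big(\ul{\|F\|_{H^1}}+1\big).
\]
Now use \eqref{UF} with a small $\eta$, Lemma \ref{time} and \eqref{rpi}. We obtain
\[
\ul{\|U\|_{H^3}}+\ep^{-1}\sup\|r-1\|_{H^2}+\ep\sup\|\pi\|_{H^2}\le C_1 .
\]

Take $m=1$. The last term in \eqref{Y} is now at most $C_1\ep\|U\|_{H^3}$. By \eqref{kernel}, $\sup Y_1\le C_1(\sup\|F\|+1)$. Using \eqref{UF}, Lemma \ref{time} and \eqref{rpi} once more, we get
\[
\sup\big(\|U\|_{H^2}+\ep^{-2}\|r-1\|_{H^1}\big)\le C_1 .
\]
Every term in \eqref{N} is now bounded by $C_1$.
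\end{proof}

\subsection{Construction of the strong solution}\label{construction}

\begin{proof}[Proof of Proposition \ref{shadow}]
We may assume $t_0=0$. The numbers $N$ and $K$ have been fixed in terms of $M$. Next fix $\Lambda$ larger than the constant $C_1$ of Lemma \ref{high}, and larger than the initial value of $\|U\|_{H^2}+\|U_t\|$ for all $v_0\in\mathcal B_M$ and $\|g(0)\|\le1$. We shall then choose, in this order, a delay $\tau\in(0,1)$, $\delta_1$ and $\ep_1$. The constants $C$ below do not depend on these three numbers.

Choose $v_0\in\mathcal B_M$ with $\cE(\rho(0),u(0)|1,v_0)<\delta_1$. Let $(r,U)$ start from $(1,v_0)$ with the force $f+g$, where
\[
g(t)=2Ky(t-\tau),\qquad y(t)=P_N\big(\rho(u-U)\big)(t)\ \ (t\ge0),\qquad y(t)=y(0)\ \ (t<0).
\]
By \eqref{mom}, $y'=\sum_{j\le N}\cR(e_j)e_j$, which is square integrable in time. If $(r,U)$ is known on $[0,T]$, then $g$ is known on $[0,T+\tau]$ and is of class $H^1$ in time. Proposition \ref{local} therefore constructs $(r,U)$ step by step, and continues it as long as \eqref{boot} holds. The quantities in \eqref{boot} are continuous in $T$. If $\delta_1$ is small, the three inequalities are strict for small $T$. It remains to show that \eqref{boot} on $[0,T]$ implies the same inequalities with a fixed margin.

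Assume \eqref{boot}, and put
\[
Z=\sup_{0\le t\le T}e^{c_0t/2}\Big(\cE(t)+\int_{I_t}\|\nabla w\|^2ds\Big)<\infty .
\]
Since $\|y\|_{H^1}^2\le C\cE$, the bound \eqref{Rpsi} gives
\begin{equation}\label{gZ}
\|g(t)\|_{H^1}^2+\int_{t-2}^t\|y'\|^2ds\le CZe^{-c_0t/2},\qquad0\le t\le T .
\end{equation}
Let $z(t)=y(t-\tau)-y(t)$. By \eqref{gZ}, $\int_{I_t}\|z\|^2ds\le C\tau^2Ze^{-c_0t/2}$. Since $g=P_Ng$, we have $\int\rho g\cdot w=2K\int(y+z)\cdot y$. If $16K\ep^{1/2}\le1$, it follows that
\[
\cG\le-K\|y\|^2+2K\|y\|\|z\|+\frac K2\big(\|y\|^2+\|z\|^2\big)\le3K\|z\|^2 .
\]
As $0$ is a regular time, \eqref{intineq} gives $Z\le C_0\delta_1+C\tau^2Z$. Fix $\tau$ with $C\tau^2\le\frac12$. Then
\begin{equation}\label{Zbound}
Z\le2C_0\delta_1 .
\end{equation}

By \eqref{gZ} and \eqref{Zbound}, the first quantity in \eqref{boot} is at most $C\delta_1^{1/2}\le\frac12$ for small $\delta_1$. The third is at most $\Lambda$ by Lemma \ref{high}.

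For the second, fix $t$ and choose $v\in\mathcal B_M$ with $\cE(\rho(t),u(t)|1,v)<\delta_1$. Then $\int\rho|U-v|^2\le4\cE(t)+4\delta_1\le C\delta_1$, and so
\[
\|U-v\|^2\le C\delta_1+\|\rho-1\|_1\|U-v\|_\infty^2\le C(\delta_1+\ep).
\]
Since $\|U-v\|_{H^2}\le2\Lambda+M$, interpolation gives $\|\nabla U\|\le M+C(\delta_1+\ep)^{1/4}$. This is at most $M+\frac12$ for small $\delta_1$ and $\ep_1$.

Hence $(r,U)$ exists on $[0,\infty)$ and $\cN_{[0,\infty)}(r,U)\le\Lambda$. The estimate \eqref{track} follows from \eqref{gZ} and \eqref{Zbound}.
\end{proof}

\section{Proof of the main theorems}

From now on, $R$ is the constant of Lemma \ref{absorb} and $M$ is that of Lemma \ref{incomp}. The constants $\delta_1$ and $\Lambda$ are given by Proposition \ref{shadow} for these values.

\subsection{Regularity of entire solutions}

We first check the hypothesis of Proposition \ref{shadow}.

\begin{lemma}\label{limit}
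For each $\delta>0$ there are $\ep_\delta,T_\delta>0$ with the following property. Let $\ep<\ep_\delta$, and let $(\rho,u)$ be a weak solution of \eqref{CNS} on $(t-T_\delta,\infty)$ with $E\le R$. If $d=3$, assume that it is steady. Then $\cE(\rho(t),u(t)|1,v_*)<\delta$ for some $v_*\in\mathcal B_M$. If $d=2$, one can take $v_*\in\cA_0$.
\end{lemma}

\begin{proof}
If not, then after a shift in time there are $\ep_n\to0$ and solutions $(\rho_n,u_n)$ on $(-n,\infty)$ for which the conclusion fails at $t=0$. By \eqref{energy}, a subsequence of $u_n$ converges weakly in $L^2_{loc}(\R;H^1_0)$ to some $v$. Since $\|\rho_n-1\|_{\gamma_0}\le C\ep_n$, both $\rho_nu_n$ and $\sqrt{\rho_n}\,u_n$ tend to $v$ in distributions. Hence $\dv v=0$ and $v\in L^\infty(\R;L^2)$.

For each $j$, the momentum equation shows that $\int\rho_nu_n\cdot e_j$ is bounded in $H^1_{loc}(\R)$. Thus $P_Nu_n\to P_Nv$ in $L^2_{loc}(\R;L^2)$ for every $N$. The norm of $P-P_N$ from $H^1_0$ to $L^2$ tends to zero. Therefore $Pu_n\to v$ strongly and $Qu_n\to0$ weakly in $L^2_{loc}(\R;L^2)$.

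Let $V\in C_c^\infty(\R\times\Omega)$ be solenoidal. Apply Lemma \ref{acoustic} with $(r,U)=(1,0)$ and $g=-f$. The function $\cJ$ has compact support and $\eta$ is arbitrary, so
\[
\int_\R\!\int(Qu_n\cdot\nabla V)\cdot Qu_n\,dt\to0 .
\]
Also $\int|\rho_n-1||u_n|^2\le C\ep_n\|\nabla u_n\|^2$. We can thus pass to the limit in the momentum equation tested with $V$. It follows that $v$ solves \eqref{INS}, and Lemma \ref{incomp} applies to it.

For every $\ep$, the pair $(1,v)$ is a strong solution of \eqref{CNS} with force $f-\nabla\Pi$, and $\cN_\R(1,v)\le M$. Apply \eqref{diffineq} with $(r,U)=(1,v)$ and $g=-\nabla\Pi$. For $T>0$ and large $n$, we get
\[
\cE(\rho_n,u_n|1,v)(0)\le Ce^{-2c_0T}+2\int_{-T}^0e^{2c_0s}\cG_n(s)\,ds+C\ep_n^\alpha .
\]
The integral tends to zero as $n\to\infty$. Indeed, $P_N(u_n-v)\to0$ strongly, $u_n-v\to0$ weakly, and
\[
\int\rho_n\nabla\Pi\cdot(u_n-v)=\int\nabla\Pi\cdot(u_n-v)+O(\ep_n)\|\nabla\Pi\|_{H^1}\|u_n-v\|_{H^1}.
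\]
Letting $n\to\infty$ and then $T\to\infty$ gives a contradiction, with $v_*=v(0)$.
\end{proof}

\begin{lemma}\label{regular}
Let $\ep$ be small, and let $(\rho,u)$ be an entire weak solution. If $d=3$, assume that it is steady. Then it is strong and $\cN_\R(\rho,u)\le\Lambda$.
\end{lemma}

\begin{proof}
By Lemmas \ref{absorb} and \ref{limit}, $E\le R$ and $\mathcal D_M<\delta_1$ on $\R$. Choose regular times $t_n\to-\infty$, and let $(r_n,U_n)$ be the strong solution on $[t_n,\infty)$ given by Proposition \ref{shadow}. By \eqref{track} and \eqref{small}, $r_n\to\rho$ in $L^\infty_{loc}(\R;L^{\gamma_0})$ and $U_n\to u$ in $L^2_{loc}(\R;H^1)$. The bound $\cN_{[t_n,\infty)}(r_n,U_n)\le\Lambda$ passes to the limit by weak lower semicontinuity. In particular $\rho\ge\frac12$, and $\rho_t=-\dv(\rho u)\in L^\infty H^1$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Let $X$ be the space of $\xi=(\sigma,w)\in L^2\times L^2$ with $\av\sigma=0$, with the norm $\|\xi\|_X^2=\ep^{-2}\|\sigma\|^2+\|w\|^2$.

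\medskip\noindent\textbf{Proof of (a), (b) and (d).}
The regularity in (a) is Lemma \ref{regular}. If $\xi$ is the difference of two entire solutions, then $\cE\asymp\|\xi\|_X^2$ and $\cG\le C\cE$. By \eqref{intineq} and Gronwall's lemma,
\begin{equation}\label{Lip}
\sup_{[0,T]}\|\xi\|_X^2+\int_0^T\|\nabla w\|^2dt\le C_T\|\xi(0)\|_X^2 .
\end{equation}
So $\Sigma(t):(\rho,u)(0)\mapsto(\rho,u)(t)$ is well defined and Lipschitz on $\cA_\ep$. It is onto, because time shifts of entire solutions are entire.

For fixed $\ep$, strong solutions with $\cN\le\Lambda$ are bounded in $H^2$ and uniformly Lipschitz in time with values in $L^2$. On bounded time intervals they are therefore precompact in the space of continuous functions with values in $H^1\cap C(\overline\Omega)$. This suffices to pass to the limit in the equations. In particular, $\cA_\ep$ is compact.

Let $(\rho_n,u_n)$ be solutions as in (b), and let $t_n\to\infty$. By Lemmas \ref{absorb} and \ref{limit}, Proposition \ref{shadow} applies to each of them from a regular time which is bounded in terms of $E_0$ and the data. Let $(r_n,U_n)$ be the resulting strong solutions. A subsequence of $(r_n,U_n)(t_n+\cdot)$ converges as above to a pair $(r,U)$ defined on $\R$. By \eqref{track} the additional forces tend to zero, so $(r,U)$ is an entire solution of \eqref{CNS}. By \eqref{equiv} and \eqref{track},
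\begin{align*}
\cE\big(\rho_n(t_n),u_n(t_n)|r(0),U(0)\big)\le{}&C\cE(\rho_n,u_n|r_n,U_n)(t_n)\\
&+C\ep^{-2}\|(r_n,U_n)(t_n)-(r,U)(0)\|_\infty^2\to0 .
\end{align*}
As the sequences were arbitrary, this proves (b). It also shows that $\cA_\ep\neq\emptyset$.

Finally, Lemma \ref{limit} and $\rho\ge\frac12$ give (d) with the $L^2$ norm in place of the $H^1$ norm. Interpolation with the uniform $H^2$ bounds gives (d). \hfill$\Box$

\medskip\noindent\textbf{Proof of (c).}
In this proof $c_3,c_4,\dots$ depend only on $\Omega$.

\emph{Step 1: linearization.} Let $(r,U)$ be an entire solution, and consider
\begin{equation}\label{lin}
\begin{cases}
\sigma_t+\dv(\sigma U+rw)=F_1,\\
r(w_t+U\cdot\nabla w+w\cdot\nabla U)+\ep^{-2}r\nabla(r^{\gamma-2}\sigma)-Lw+r^{-1}\sigma LU=F_2,\\
w|_{\pt\Omega}=0 .
\end{cases}
\end{equation}
Let $\xi(0)\in X$, $F_1\in L^2L^2$ with zero mean, and $F_2\in L^2H^{-1}$. There is a unique solution $\xi\in C([0,T];X)$ with $w\in L^2H^1_0$ and $w_t\in L^2H^{-1}$. Indeed, the first line is a transport equation with $U\in L^2W^{1,\infty}$, the second is a parabolic system, and solving them alternately is a contraction on short time intervals. The solution satisfies
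\begin{equation}\label{linenergy}
\begin{aligned}
&\frac12\frac d{dt}\int\big(r|w|^2+\ep^{-2}r^{\gamma-2}\sigma^2\big)+D(w,w)\\
&\quad=-\int r(w\cdot\nabla U)\cdot w-\frac{\gamma-1}{2\ep^2}\int r^{\gamma-2}\sigma^2\dv U-\int\frac\sigma rLU\cdot w\\
&\qquad+\ep^{-2}\int r^{\gamma-2}\sigma F_1+(F_2,w)_{H^{-1},H^1_0}.
\end{aligned}
\end{equation}
Let $\cL:X\to X$ be the map $\xi(0)\mapsto\xi(T)$ for $F_1=F_2=0$.

Let $(\rho,u)$ be another entire solution. The difference $\xi=(\rho-r,u-U)$ solves \eqref{lin} with $F_1=-\dv(\sigma w)$ and
\[
F_2=-rw\cdot\nabla w-\ep^{-2}r\nabla\Big(\frac{\rho^{\gamma-1}-r^{\gamma-1}}{\gamma-1}-r^{\gamma-2}\sigma\Big)-\frac\sigma\rho Lw+\frac{\sigma^2}{r\rho}LU .
\]
Put $\delta=\|\xi(0)\|_X$. In the rest of this step, constants may depend on $\ep$ and $T$. Interpolating between \eqref{Lip} and the $H^2$ bounds gives $\|\xi\|_{W^{1,4}}\le C\delta^{1/4}$. Moreover,
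\[
\|F_1\|+\|F_2\|_{H^{-1}}\le C\|\xi\|_{W^{1,4}}\big(\|\nabla w\|+k\|\sigma\|\big).
\]
Apply \eqref{linenergy} and Gronwall's lemma to the difference between $\xi$ and the solution of the homogeneous system with the same initial value. Using \eqref{Lip}, we obtain, uniformly on $\cA_\ep$,
\begin{equation}\label{quasi}
\|\xi(T)-\cL\xi(0)\|_X\le C\delta^{5/4}.
\end{equation}

\emph{Step 2: an adapted inner product.} Now let $F_1=F_2=0$. By the equations for $(r,U)$, the second line of \eqref{lin} is equivalent to
\[
(rw)_t+\pt_j(rU_jw)+rw\cdot\nabla U+\ep^{-2}\nabla(r^{\gamma-1}\sigma)=Lw-\sigma(\dot U-f).
\]
Test it with $B\sigma$. By \eqref{B}, $\|B\sigma\|_{H^1}\le C\ep\|\xi\|_X$ and $\|\pt_tB\sigma\|\le c_3\|w\|+C\ep\|\xi\|_X$. Hence, for small $\ep$,
\begin{equation}\label{linB}
\frac d{dt}\int rw\cdot B\sigma\ge\frac1{2\ep^2}\|\sigma\|^2-2c_3\|w\|^2-C\ep k\|\xi\|_X\big(\|\nabla w\|+\|\xi\|_X\big).
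\end{equation}
Put $b=\mu\Gr=\mu^{-1}\|f\|$, and define the quadratic form
\[
\cQ_t(\xi)=\int\big(r|w|^2+\ep^{-2}r^{\gamma-2}\sigma^2\big)-2b\int rw\cdot B\sigma .
\]
The last term is $O(b\ep)\|\xi\|_X^2$. So, however large $b$ is, $\frac12\|\xi\|_X^2\le\cQ_t(\xi)\le2\|\xi\|_X^2$ for small $\ep$. Along solutions, $\frac12\frac d{dt}\cQ_t(\xi)=\mathfrak q_t(\xi)$ for a quadratic form $\mathfrak q_t$. The estimates \eqref{linenergy}, \eqref{linB} and \eqref{divU} show that
\begin{equation}\label{qform}
\mathfrak q_t(\xi)\le-\frac\mu2\|\nabla w\|^2+\int\big(2|\nabla U|+c_4b\big)|w|^2-\Big(\frac b2-C\ep^{1/4}k^2\Big)\|\xi\|_X^2 .
\end{equation}

\emph{Step 3: contraction of volumes.} Take $n$ solutions which are linearly independent at time $T$, and hence on $[0,T]$. Let $\Gamma(t)$ be their Gram determinant with respect to $\cQ_t$. For almost every $t$,
\[
\frac12(\log\Gamma)'=\sum_{j=1}^n\mathfrak q_t(\xi_j),
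\]
where $\xi_j=(\sigma_j,w_j)$ is a $\cQ_t$-orthonormal basis of their span at time $t$. We have $\frac12\le\|\xi_j\|_X^2\le2$, and $\|\sum a_jw_j\|^2\le2\sum a_j^2$ for all $a\in\R^n$. For families in $H^1_0$ with the latter property, the Lieb--Thirring inequality in the form of \cite{GMT} states that $\varrho=\sum|w_j|^2$ satisfies
\[
\|\varrho\|^2\le c_5\sum_j\|\nabla w_j\|^2,
\]
with $c_5$ independent of $n$. By \eqref{qform} and Young's inequality,
\[
\frac12(\log\Gamma)'\le\frac{c_6}{\mu}\big(\|\nabla U\|^2+b^2\big)-n\Big(\frac b4-C\ep^{1/4}k^2\Big).
\]
From \eqref{energy}, $r\le\frac32$ and the Poincar\'e inequality, $\int_0^T\|\nabla U\|^2dt\le2R/\mu+c_7b^2T$. Take $\ep$ so small that $C\ep^{1/4}\int_0^Tk^2dt\le bT/16$ for all $T\ge1$.

Let $\mathcal V_n$ be the supremum of the factors by which $\cL$ multiplies $n$-dimensional volumes in $X$. Passing between $\cQ_t$ and the norm of $X$ at $t=0$ and $t=T$ costs a factor of at most $2^n$, and $2^n\le e^{nbT/16}$ for large $T$. Since $b^2/\mu=b\,\Gr$, we conclude that
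\begin{equation}\label{volume}
\mathcal V_n\le\exp\Big(bT\Big(c_8\Gr-\frac n8\Big)\Big)\qquad\text{for all }n\ge1,
\end{equation}
for all large $T$, uniformly on $\cA_\ep$.

\emph{Step 4: covering.} We finish with the standard covering argument (cf.\ \cite[Chapter V]{Temam}). Put $\theta=e^{-bT/16}$, with $T$ so large that $6\theta<1$. Let $X_+$ be the spectral subspace of $\cL^*\cL$ for the interval $(\theta^2,\infty)$. If $X_+$ contains a subspace of dimension $n$, then $\theta^n\le\mathcal V_n$. By \eqref{volume},
\[
m:=\dim X_+\le16c_8\Gr .
\]
The operator $\cL$ maps the unit ball of $X_+$ onto an ellipsoid with semiaxes $a_1,\dots,a_m>\theta$. By comparison of volumes, this ellipsoid is covered by at most $\prod_j(3a_j/\theta)$ balls of radius $\theta$. By \eqref{volume}, this number is at most
\[
\mathfrak m:=3^{16c_8\Gr}\exp(c_8bT\,\Gr).
\]
The norm of $\cL$ on $X_+^\perp$ is at most $\theta$. Hence the image of the unit ball of $X$ is covered by at most $\mathfrak m$ balls of radius $2\theta$.

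Let $\mathfrak n(\delta)$ be the least number of balls of radius $\delta$, centered on $\cA_\ep$, that cover $\cA_\ep$. By \eqref{quasi}, for small $\delta$ the map $\Sigma(T)$ sends the part of $\cA_\ep$ in such a ball into a union of at most $\mathfrak m$ balls of radius $3\theta\delta$. Doubling the radii, we can move their centers onto $\cA_\ep$. Since $\Sigma(T)\cA_\ep=\cA_\ep$, we get $\mathfrak n(6\theta\delta)\le\mathfrak m\,\mathfrak n(\delta)$. Iteration gives
\[
\dim_F\cA_\ep=\limsup_{\delta\to0}\frac{\log\mathfrak n(\delta)}{\log(1/\delta)}\le\frac{c_8\Gr\,(bT+16\log3)}{bT/16-\log6}.
\]
Letting $T\to\infty$ yields $\dim_F\cA_\ep\le16c_8\Gr$. For fixed $\ep$ the norm of $X$ is equivalent to that of $L^2\times L^2$, so (c) is proved. \hfill$\Box$

\subsection{Proof of Theorem \ref{main2}}

Take $N$ and $K$ from Lemma \ref{stability} with $\Lambda_1=\Lambda$. By Lemmas \ref{absorb} and \ref{limit}, there is a regular time of $(\rho_1,u_1)$ after which both energies are at most $R$ and Proposition \ref{shadow} applies to $(\rho_1,u_1)$. Let $(r,U)$ and $g$ be given by that proposition. Apply Lemma \ref{stability} to $(\rho_2,u_2)$ and the same $(r,U)$. Here
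\[
\cG\le2K\|P_N(u_1-u_2)\|^2+2K\|u_1-U\|^2+C\|g\|_{H^1}+\|g\|^2 .
\]
By the hypothesis and \eqref{track}, the integral of the right side over $(t,t+1)$ tends to zero. Thus \eqref{track} and \eqref{intineq} give
\[
\cE(\rho_i,u_i|r,U)(t)+\int_t^{t+1}\|\nabla(u_i-U)\|^2ds\to0,\qquad i=1,2 .
\]
By \eqref{equiv}, $\|\rho_i-r\|_\gamma\to0$. Since $\rho_iu_i-rU=\rho_i(u_i-U)+(\rho_i-r)U$, we also have $\|\rho_iu_i-rU\|_1\to0$. The triangle inequality completes the proof. \hfill$\Box$

\subsection{Proof of Theorem \ref{main3}}

A steady weak solution is entire. By Lemma \ref{regular}, it is strong, with $\|u\|_{H^3}\le\Lambda$ and $\|\rho-1\|_{H^2}\le\Lambda\ep$. The momentum equation reads
\[
\ep^{-2}\nabla\rho=\rho^{1-\gamma}\big(Lu+\rho f-\rho u\cdot\nabla u\big),
\]
and its right side is bounded in $H^1$. Since $\av\rho=1$, we get $\|\rho-1\|_{H^2}\le C\ep^2$.

Take $N$ from Lemma \ref{stability} with $\Lambda_1=\Lambda$. For two steady solutions with the same $P_Nu$, we have $\cG=0$, and $\cE$ is constant in time. Letting $t-t_0\to\infty$ in \eqref{intineq} gives $\cE=0$. \hfill$\Box$

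\end{document}
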